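\documentclass[10pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\M{\mathcal M}
\def\V{\mathcal V}
\def\A{\mathcal A}
\def\MU{\underline{\mathcal M}}

\begin{document}

\title[Minimal Area Metrics]{Minimal Area Metrics and Decompositions of Compactified Moduli Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zwiebach's minimal area problem asks for the conformal metric of least area on a punctured Riemann surface in which no noncontractible closed curve is shorter than one. We first show that this metric exists in every genus, has Sobolev regularity, and is a flat cylinder near each puncture. We then use it to decompose the real oriented blowup of the Deligne-Mumford space into Feynman diagrams, and obtain string vertices that satisfy the geometric master equation. This removes the existence and smoothness hypotheses from the earlier work of Wolf and Zwiebach.
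\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A surface $Y$ of type $(g,n)$ is a compact connected Riemann surface of genus $g$ with $n\ge0$ labeled points removed, where $2g-2+n>0$. We write $\M_{g,n}$ for the moduli space and $\MU_{g,n}$ for the real oriented blowup of its Deligne-Mumford compactification \cite{ksv}. A point of $\MU_{g,n}$ is a stable curve with a tangent direction at each node, that is, a real ray in the tensor product of the two tangent lines. A {\bf metric} on $Y$ is a Borel density $\rho(z)|dz|$ with values in $[0,\infty]$, as in the theory of extremal length. It is {\bf admissible} if every noncontractible rectifiable closed curve has length at least one.

In 1990 Zwiebach proposed to build closed string field theory from the admissible metric of least area \cite{z90,z93}. (He uses $2\pi$ in place of one, and for $n>0$ the area is regularized.) The proposal needs three things: the metric must exist, it must be a flat half-infinite cylinder near each puncture, and it must remain minimal when long cylinders are cut or glued. In genus zero all this follows from the theory of Jenkins-Strebel differentials \cite{strebel,z91}. In higher genus the shortest curves may cross, and quadratic differentials no longer suffice.

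Wolf and Zwiebach \cite{wz} proved the statements about ends and gluing on the assumption that the metric exists and is complete and smooth near the punctures; see also Ranganathan \cite{ran}. Headrick and Zwiebach \cite{hz1,hz2} recast the problem as a convex program and computed examples numerically. For closed surfaces it is the conformal isosystolic problem studied by Gromov \cite{gro} and Bavard \cite{bav}. A classical argument of Fuglede \cite{fug} gives an extremal $L^2$ density, but only one that obeys the constraint on almost every curve, and it says nothing about cylinders. As far as we know, no more was available in general. Our first results need no hypotheses.

\medskip
\noindent{\bf Theorems~\ref{exist} and \ref{ends}.} \emph{Every surface $Y$ has an admissible metric $\rho_Y$ of least reduced area, unique almost everywhere. It lies in $W^{1,2}_{loc}$, and a neighborhood of each puncture is a flat half-infinite cylinder of circumference one.}

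\medskip
\noindent{\bf Corollary~\ref{cover}.} \emph{The Feynman diagrams obtained by cutting the flat cylinders of $\rho_Y$ of height greater than one cover $\M_{g,n}$ exactly once.}
\medskip

Z\'u\~niga \cite{zun}, building on Looijenga \cite{loo}, extended the description of moduli space by Strebel metrics to the real oriented blowup. He keeps a collapsing neck as a semistable sphere, seen at its own scale, and records the angle of the gluing. The resulting model is compact, so that a continuous bijection to the blowup is a homeomorphism. The second part of the paper follows a similar outline for minimal area metrics. It uses the flat cylinders above (Lemma~\ref{semistable}) to build a compact model $\MU^{diag}_{g,n}$ out of subsets $\V^\lambda_{g,n}\subset\M_{g,n}$, called vertices, together with heights and angles. The results are these.

\medskip
\noindent{\bf Theorem~\ref{homeo}.} \emph{For $\lambda\ge10$ the gluing map $\Theta:\MU^{diag}_{g,n}\to\MU_{g,n}$ is a homeomorphism.}

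\medskip
\noindent{\bf Theorem~\ref{master}.} \emph{For $\lambda\ge11$ the vertex $\V^\lambda_{g,n}$ is homeomorphic to $\MU_{g,n}$, and the vertices satisfy the geometric master equation.}
\medskip

The master equation is due to Sen and Zwiebach \cite{sz}. Solutions were known by obstruction theory \cite{cos} and from hyperbolic geometry \cite{mp,cz}. The missing existence proof for minimal area metrics was one motive for the hyperbolic construction.

Two limitations should be stated. We do not prove that $\rho_Y$ is continuous or positive away from its cylinders. Also, Corollary~\ref{cover} is a statement about sets. To obtain continuity in the last two theorems we place the cuts by a rule that differs from Zwiebach's.

\section{Sobolev Metrics}

Paths are compact and rectifiable, and $\ell_\rho$ denotes length. A property holds for {\bf almost every path} if some metric in $L^2_{loc}$ gives infinite length to all paths on which it fails. A metric in $L^2_{loc}$ is {\bf weakly admissible} if almost every noncontractible closed path has length at least one. By \cite{fug}, the weakly admissible metrics form a closed convex subset of $L^2_{loc}$, and the variation of a continuous function $u\in W^{1,2}_{loc}$ along almost every path is at most its $|du|$-length.

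A {\bf Sobolev metric} is a metric in $W^{1,2}_{loc}$. In a plane domain $\Omega$ let $a(z,r)$ be the mean of $\rho$ on the disk $B(z,r)$ and let $e(z,r)=\|\nabla\rho\|_{L^2(B(z,r))}$. We always use the representative $\rho(z)=\limsup_{r\to0}a(z,r)$. It does not depend on the chart, because the mean oscillation is at most $Ce(z,r)$, which tends to zero.

We recall three standard estimates; see \cite[Chapter 4]{eg} for background. Let $B$ be the unit disk. On a segment $\rho$ agrees almost everywhere with its trace, and the trace map from $W^{1,2}$ to $L^4$ of the segment is compact. With the inequalities of Poincar\'e and H\"older this gives
\begin{align}
\ell_\rho([y,z])&\le r\,\bigl(a(z,r)+Ce(z,r)\bigr), && r=|y-z|,\label{trace}\\
\ell_\rho([y,z])&\le C|y-z|^{3/4}\|\rho\|_{W^{1,2}(2B)}, && y,z\in B.\label{holder}
\end{align}
Next let $f\in W^{1,2}(2B)$. The points of $B$ where the means of $f$ fail to converge to a number in $(-1,1)$ can be covered by disks of radii $r_i$ with
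\begin{equation}\label{content}
\sum r_i^{3/4}\le C\|f\|^{3/2}_{W^{1,3/2}(2B)}.
\end{equation}
Indeed, suppose $\int_{B(z,r)}(|f|^{3/2}+|\nabla f|^{3/2})\le cr^{3/4}$ for all $r\le1$. Then the means at radii $r$ and $r/2$ differ by at most $Cc^{2/3}r^{1/6}$, so for small $c$ they converge in $(-1,1)$. Vitali's covering lemma handles the other points. Applied to small multiples of $f$, the estimate shows that the means have a finite limit outside a set of $\frac34$-dimensional measure zero.

Let $d(x,y)$ be the infimum of the $\rho$-lengths of polygonal paths in $\Omega$ from $x$ to $y$. We write $|\cdot|$ for outer measure in $\R$.

\begin{lem}\label{allpaths}
Let $\rho$ be a Sobolev metric and $u=d(x,\cdot)$. For every path $\gamma$ from $x$ to $y$ and every Borel set $S$,
\[ d(x,y)\le\int_{\gamma\setminus S}\rho\,|dz|+|u(S)|. \]
In particular $d$ is also the infimum over all paths.
\end{lem}

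\begin{proof}
By \eqref{holder} the function $u$ is locally $\frac34$-H\"older, so it maps $E=\{\rho=\infty\}$ to a null set. By \eqref{trace} its pointwise Lipschitz constant at $z$ is at most $\rho(z)$. Parametrize $\gamma$ by Euclidean arc length. A set of parameters on which $u\circ\gamma$ has pointwise Lipschitz constant at most $M$ has its measure multiplied by at most $M$. Partitioning according to the value of $\rho$ gives $|u(\gamma\setminus(S\cup E))|\le\int_{\gamma\setminus S}\rho\,|dz|$. Finally, $u(\gamma)$ contains $[0,d(x,y)]$.
\end{proof}

The next lemma is related to results on nondegenerate Sobolev metrics in \cite{dlx}. Here the limit is allowed to vanish.

\begin{lem}\label{limits}
Let $\rho_k\to\rho$ in $L^2_{loc}(\Omega)$, with $\rho_k$ bounded in $W^{1,2}_{loc}(\Omega)$. Then $\ell_{\rho_k}\to\ell_\rho$ on each polygonal path. If $\gamma_k$ are paths in a fixed compact set $K$ whose endpoints tend to $x$ and $y$, then $d(x,y)\le\liminf\ell_{\rho_k}(\gamma_k)$.
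\end{lem}

\begin{proof}
The first claim is the compactness of the trace. For the second we may assume by \eqref{holder} that the endpoints are $x$ and $y$. Put $u=d(x,\cdot)$ and fix $\epsilon\in(0,1)$.

We first find $\eta>0$ with $|u(K\cap\{\rho\le\eta\})|<\epsilon$. Cover $K$ by disks $B_j=B(z_j,r)$ whose doubles have bounded overlap. Set $a_j=a(z_j,2r)$, $e_j=e(z_j,2r)$ and $\theta_j=\min(1,e_j/a_j)$, with $\theta_j=1$ if $a_j=0$. For $S_j=B_j\cap\{\rho\le a_j/2\}$ we claim that
\[ |u(S_j)|\le Cre_j\theta_j^{1/2}. \]
If $\theta_j=1$ this holds because $u$ oscillates by at most $Cr(a_j+e_j)$ on $B_j$. Otherwise rescale $B_j$ to $B$. Then $u/(ra_j)$ has bounded $\frac34$-H\"older constant, and \eqref{content} for $f=2(\rho/a_j-1)$ gives $|u(S_j)|\le Cra_j\theta_j^{3/2}$, as claimed.

By Cauchy-Schwarz, $\sum|u(S_j)|\le C(\sum\theta_je_j^2)^{1/2}$. This tends to zero with $r$ by dominated convergence: $\theta_j\to0$ around almost every point where $\rho>0$, and $\nabla\rho=0$ almost everywhere on $\{\rho=0\}$. Fix a small $r$ and choose $\eta$ below half of every positive $a_j$. Then $K\cap\{\rho\le\eta\}\subset\bigcup S_j$.

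The functions $f_k=\bigl(2(\rho-\rho_k)/(\epsilon\eta)-1\bigr)_+$ are locally bounded in $W^{1,2}$ and vanish outside sets whose measure tends locally to zero. So they tend to zero in $W^{1,3/2}_{loc}$. By \eqref{content} and \eqref{holder}, the sets $T_k=K\cap\{\rho\ge\rho_k+\epsilon\eta\}$ satisfy $|u(T_k)|\to0$. On $K$ outside $T_k\cup\{\rho\le\eta\}$ we have $(1-\epsilon)\rho\le\rho_k$. Lemma~\ref{allpaths} now gives
\[ d(x,y)\le(1-\epsilon)^{-1}\ell_{\rho_k}(\gamma_k)+\epsilon+o(1).\qedhere \]
\end{proof}

\begin{lem}\label{weakstrong}
A weakly admissible Sobolev metric on a hyperbolic Riemann surface is admissible.
\end{lem}

\begin{proof}
Let $\Omega$ be the universal cover and $\tau\ne1$ a deck transformation. Take a polygonal path from $x$ to $\tau x$ with at least two segments. Move its vertices independently, keeping the last one equal to $\tau$ of the first. By Fubini's theorem a given metric in $L^2_{loc}$ gives finite length to almost all of these paths, so almost all have $\rho$-length at least one. The length depends continuously on the vertices, by the trace theorem and the density of smooth functions. Hence $d(x,\tau x)\ge1$, and Lemma~\ref{allpaths} applies.
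\end{proof}

We use calibrations to certify lengths, following \cite{hz1}.

\begin{lem}\label{calib}
An admissible Sobolev metric on an annulus has a {\bf calibration}: a continuous map $u$ to $\R/\Z$ of degree one whose variation along each path is at most the length of the path. In particular $u\in W^{1,2}_{loc}$ and $|du|\le\rho$.
\end{lem}

\begin{proof}
Write the annulus as a horizontal strip modulo $\Z$. A closed polygonal path of degree $k$ splits into simple loops, at least $|k|$ of which are noncontractible. Thus $d(x,x+k)\ge|k|$. Fix $x$ and take $u(z)=\inf_{k\in\Z}\,(d(x+k,z)+k)$.
\end{proof}

\section{Minimal Area Metrics}

\subsection{Existence}

On a conformal cylinder $(\R/\Z)\times I$ we use the coordinate $\zeta=x+it$. If the cylinder is noncontractible in $Y$ and $\rho$ is weakly admissible, then $\int_0^1\rho\,dx\ge1$ for almost every $t$, and so
\begin{equation}\label{excess}
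\int_0^1\rho^2\,dx-1\ \ge\ \int_0^1(\rho-1)^2\,dx.
\end{equation}
Choose disjoint cylinders $(\R/\Z)\times(0,\infty)$ around the punctures, with complement $Y_0$. The {\bf reduced area} is
\[ \A(\rho)=\int_{Y_0}\rho^2+\sum_{\text{punctures}}\int_0^\infty\Bigl(\int_0^1\rho^2\,dx-1\Bigr)dt\ \in[0,\infty]. \]
Another choice has $\zeta'=\zeta+\text{const}+O(e^{-2\pi t})$. When $\A(\rho)$ is finite, $\rho-1$ is square integrable on the ends, so the new choice only adds a constant to $\A$.

The following estimate is a form of the method of difference quotients. Deforming a metric in two opposite directions and averaging cancels the first order loss of conformality.

\begin{prop}\label{regular}
Let $\rho$ be a weakly admissible metric on a Riemann surface whose area cannot be lowered by a weakly admissible change on a compact set. Then $\rho$ is a Sobolev metric, and in every chart containing $2B$ we have $\|\nabla\rho\|_{L^2(B)}\le C\|\rho\|_{L^2(2B)}$ with $C$ universal.
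\end{prop}

\begin{proof}
Fix a smooth vector field $V$ with compact support $K\subset2B$, and let $\psi_h$ be its flow and $J_h$ the Jacobian. For small $h>0$ put
\[ \rho_\pm=(\rho\circ\psi_{\pm h})J_{\pm h}^{1/2},\qquad N=\|\rho\|_{L^2(K)}=\|\rho_\pm\|_{L^2(K)},\qquad D=\|\rho_+-\rho_-\|_{L^2(K)}. \]
For a unit vector $T$ at $z$ we have $|d\psi_{\pm h}T|=J_{\pm h}^{1/2}\bigl(1\pm hb(z,T)+O(h^2)\bigr)$ with $b$ bounded. The average of the $\rho$-lengths of $\psi_h\gamma$ and $\psi_{-h}\gamma$ is therefore at most the length of $\gamma$ in the metric
\[ \sigma=\tfrac12(\rho_++\rho_-)+C\,\mathbf 1_K\bigl(h|\rho_+-\rho_-|+h^2(\rho_++\rho_-)\bigr). \]
So $\sigma$ is weakly admissible, and it equals $\rho$ outside $K$. By the parallelogram law
\[ N^2\le\int_K\sigma^2\le N^2-\tfrac14D^2+C(hDN+h^2N^2), \]
whence $D\le ChN$. As $h\to0$ the quotient $(\rho_+-\rho_-)/2h$ tends to $V\rho+\frac12(\operatorname{div}V)\rho$ in the sense of distributions. Now take fields $V$ equal to the two coordinate fields on $B$.
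\end{proof}

\begin{thm}\label{exist}
The reduced area has a unique minimizer $\rho_Y$ among weakly admissible metrics. It is an admissible Sobolev metric.
\end{thm}

\begin{proof}
Fix a small universal $\epsilon_0>0$. The points of $Y$ lying on a noncontractible loop of hyperbolic length less than $\epsilon_0$ form cylinders $A_i$. These lie in disjoint standard collars and cusp neighborhoods, at distance at least one from their boundaries \cite{bus}. Let $\sigma_0$ be $|d\zeta|$ on each $A_i$ and $\epsilon_0^{-1}$ times the hyperbolic metric elsewhere. It dominates $|d\zeta|$ on the standard neighborhoods. A noncontractible curve misses all $A_i$, or stays in one standard neighborhood, or runs from some $A_i$ out of its neighborhood. In each case its $\sigma_0$-length is at least one. Also $\A(\sigma_0)<\infty$.

For weakly admissible metrics of finite reduced area,
\begin{equation}\label{parallel}
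\A\bigl(\tfrac12(\rho+\sigma)\bigr)=\tfrac12\A(\rho)+\tfrac12\A(\sigma)-\tfrac14\|\rho-\sigma\|^2_{L^2(Y)}.
\end{equation}
Thus every minimizing sequence is Cauchy for the $L^2$ distance. Its limit is weakly admissible, is a minimizer by Fatou's lemma, and is unique by \eqref{parallel}. Proposition~\ref{regular} and Lemma~\ref{weakstrong} finish the proof.
\end{proof}

Comparison with $\sigma_0$ and \eqref{excess} give the bound
\begin{equation}\label{thin}
\sum_i\int_{A_i}(\rho_Y-1)^2\le2\pi(2g-2+n)\,\epsilon_0^{-2}.
\end{equation}

\subsection{Tubes}

In this subsection $\rho=\rho_Y$. A {\bf tube} is a noncontractible open cylinder $(\R/\Z)\times I\subset Y$ on which $\rho=|d\zeta|$. Its {\bf height} is the length of $I$, and its horizontal circles are called {\bf rings}.

For a simple noncontractible curve $\gamma$ let $Y_\gamma\to Y$ be the annular cover, and fix a calibration $u$ on it. A point of $Y_\gamma$ is {\bf isolated} if every loop of length less than two at its image lifts to a loop at that point. A ring homotopic to $\gamma$ is isolated if all points of its closed lift are. A ring at distance at least one from both ends of a tube is isolated. On a lifted tube $u$ increases by one along each ring, so $du=\pm dx$ there.

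That a region met by only one family of shortest curves should be flat is the principle of \cite{ran,wz}. Here is a version for our metrics.

\begin{lem}\label{harmonic}
Let $U\subset Y_\gamma$ be a connected open set of isolated points.
\begin{enumerate}
\item On $U$ the form $\omega=du+i\star du$ is holomorphic and $\rho=|\omega|$.
\item Suppose $\omega(p)\ne0$ and all paths of length less than one from $p$ stay in a compact set $K\subset U$. Then the horizontal trajectory of $\omega$ through $p$ either closes up with length one or reaches a zero of $\omega$ in $K$ within length one.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D\Subset U$ be a small disk, identified with its image in $Y$. Replace $u$ on $D$ by the harmonic function with the same boundary values and call the result $v$. Let $\sigma$ equal $\frac12(\rho+|dv|)$ on $D$ and $\rho$ on the rest of $Y$.

To see that $\sigma$ is weakly admissible, we need only consider noncontractible closed curves that meet $D$ and have $\rho$-length less than two. Such a curve has a closed lift through $D$. The lift meets no other preimage of $D$. Otherwise one nontrivial loop would lift to loops at two points of a fiber, whereas a maximal cyclic subgroup of $\pi_1Y$ is malnormal. So $\sigma\ge\frac12|d(u+v)|$ along the lift, and almost every such curve has $\sigma$-length at least one.

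Since $\int_D|dv|^2\le\int_D|du|^2\le\int_D\rho^2$, uniqueness forces $\sigma=\rho$. Then both inequalities are equalities, so $u=v$ and $\rho=|du|$ on $D$. This proves (1).

For (2), suppose that the noncontractible loops at $p$ all had length at least $1+2\delta$ for some $\delta>0$. By \eqref{holder}, those meeting a small disk around $p$ would have length at least $1+\delta$. We could then lower the area by dividing $\rho$ by $1+\delta$ on the disk. So there are loops at $p$ of degree one with lengths tending to one, and they lie in $K$. The Arzel\`a-Ascoli theorem for the flat metric $|\omega|$ gives a loop at $p$ with $\int\operatorname{Re}\omega=1=\int|\omega|$. It runs along horizontal trajectories.
\end{proof}

\begin{lem}\label{rings}
An isolated ring meets no other ring. Two distinct homotopic isolated rings lie in a common tube, and the rings between them are isolated. A tube of height greater than one meets no rings but its own.
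\end{lem}

\begin{proof}
A ring that meets an isolated ring $c$ has a closed lift to $Y_c$ meeting that of $c$. Both lifts are integral curves of $\nabla u$, so they coincide.

Two distinct homotopic isolated rings thus bound an annulus. A loop at a point of this annulus either stays inside or can be rebased at its first exit point. So all points of the lifted annulus are isolated. By Lemma~\ref{harmonic}, $\omega$ is holomorphic near the closed annulus, and both boundary curves are regular trajectories. It has no zeros by the Poincar\'e-Hopf theorem. Hence $\int\omega$ identifies the annulus with a flat cylinder.

Finally, rings are geodesics. A geodesic that enters a tube and is not horizontal crosses all of it.
\end{proof}

We now let an annulus converge to part of the semistable sphere $\C/\Z$ with its flat metric. The metric turns out to be exactly flat before the limit is reached.

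\begin{lem}\label{semistable}
There is a universal $\epsilon_1>0$ with the following property. Let $A=(\R/\Z)\times(-5,5)$ be a noncontractible conformal cylinder in $Y$ with $\int_A(\rho-1)^2<\epsilon_1$. Then $\rho=|\omega|$ on $\{|t|<2\}$ for a holomorphic form $\omega$, and each point with $t=0$ lies on an isolated ring contained in $\{|t|<1\}$. As the integral tends to zero, $\omega\to d\zeta$ locally uniformly.
\end{lem}

\begin{proof}
It suffices to consider a sequence of such cylinders, in any surfaces, with integrals tending to zero. By Proposition~\ref{regular} the metrics are bounded in $W^{1,2}_{loc}(A)$. Lemma~\ref{limits}, applied to $A$ as a plane annulus, shows that paths from $\{|t|\le2\}$ to $\{|t|=4\}$ have length at least $2-o(1)$. So eventually all points of $U=\{|t|<2\}$ are isolated, and $\rho=|f\,d\zeta|$ on $U$ with $f$ holomorphic. We have $|f|\to1$ in $L^2(U)$ and $\operatorname{Re}\int_0^1f\,dx=1$, which forces $f\to1$ locally uniformly. Now apply Lemma~\ref{harmonic}(2) with $K=\{|t|\le\frac32\}$, where $f$ has no zeros.
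\end{proof}

\begin{thm}\label{ends}
Every puncture of $Y$ has a neighborhood that is a half-infinite tube. In particular, $\rho_Y$-bounded subsets of $Y$ are relatively compact.
\end{thm}

\begin{proof}
By \eqref{thin} and Lemma~\ref{semistable} there are isolated rings around the puncture and arbitrarily close to it. Any two of them bound a flat cylinder by Lemma~\ref{rings}. The union of these cylinders has infinite modulus.
\end{proof}

\subsection{Cutting and Gluing}

\begin{df}
A {\bf piece} is a compact connected Riemann surface $\Sigma$ with boundary, other than a disk, together with a metric. We require the boundary circles to have disjoint flat collars of circumference one and height greater than $\frac12$. The piece is {\bf minimal} if its metric is weakly admissible and has least area among such metrics on $\Sigma$.
\end{df}

One direction of the next theorem is Zwiebach's sewing argument \cite{z90}. The other was proved in \cite{wz} under the hypotheses recalled in the introduction.

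\begin{thm}\label{glue}
Let $(Y,\rho)$ be assembled from pieces by joining some pairs of boundary circles with flat cylinders of height $h\ge0$ and attaching half-infinite flat cylinders to the others. Then $\rho=\rho_Y$ if and only if every piece is minimal.
\end{thm}

\begin{proof}
The pieces and cylinders are $\pi_1$-injective. Suppose the pieces are minimal. A closed curve that meets an added cylinder either stays in its union with the adjacent collars or crosses collars twice. So $\rho$ is weakly admissible. Any competitor has at least as much area on each piece, and by \eqref{excess} on each finite part of each cylinder. Hence $\rho=\rho_Y$.

Conversely let $\rho=\rho_Y$. Let $\sigma$ be the weakly admissible metric of least area on a piece $\Sigma$, which exists by convexity. On the interior it is an admissible Sobolev metric, by Proposition~\ref{regular} and Lemma~\ref{weakstrong}. Write every collar as $0\le t\le a$ with the boundary at $t=a$, and fix $\frac12<b<a$. On each collar of $\Sigma$ choose a calibration $x+\phi$ for $\sigma$. Let $\chi(t)$ be a cutoff function equal to one for $t\le b$ and to zero near $a$. Let $\Sigma_b$ be $\Sigma$ without the bands $t\ge b$, and put
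\[ \sigma_\epsilon=\begin{cases}(1-\epsilon)\rho+\epsilon\sigma&\text{on }\Sigma_b,\\ |d(x+\epsilon\chi\phi)|&\text{on }\Sigma\setminus\Sigma_b,\\ \rho&\text{on }Y\setminus\Sigma.\end{cases} \]

We check that $\sigma_\epsilon$ is weakly admissible when $2b(1-\epsilon)\ge1$. For each added cylinder let $T$ be its union with the adjacent collars and $Z$ its union with their bands $t\ge b$. A closed curve that misses every $Z$ lies in $\Sigma_b$ or outside $\Sigma$, and causes no difficulty. On $T$ the metric dominates $|d(x+\epsilon\chi\phi)|$, with $\chi\phi$ extended by zero. This handles curves inside $T$. A closed curve that meets $Z$ and leaves $T$ crosses bands $0<t<b$ twice, and there $\sigma_\epsilon\ge(1-\epsilon)\rho$.

The derivative of $\A(\sigma_\epsilon)$ at $\epsilon=0$ is therefore nonnegative. The bands in $\Sigma\setminus\Sigma_b$ contribute $2\int\partial_x(\chi\phi)=0$, so $\int_{\Sigma_b}\rho(\sigma-\rho)\ge0$. On these bands $\rho=1$ and $\int_0^1\sigma\,dx\ge1$. Thus $\int_\Sigma\rho(\sigma-\rho)\ge0$, which gives $\int_\Sigma\sigma^2\ge\int_\Sigma\rho^2$.
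\end{proof}

Call a surface {\bf elementary} if all its tubes of height greater than one are homotopic to punctures. To {\bf truncate} an end, cut its maximal tube at distance $\frac12$ from the finite end. This is Zwiebach's prescription, with heights measured on flat cylinders.

\begin{coro}\label{cover}
Every surface is obtained in exactly one way, up to isomorphism, by placing elementary surfaces at the vertices of a stable graph and, for each edge, joining the two truncated ends by a flat cylinder of positive height with some twist. The glued metric is $\rho_Y$.
\end{coro}

\begin{proof}
By Lemma~\ref{rings} the maximal tubes of height greater than one are disjoint. No two are homotopic: the annulus between their middle rings would be a minimal piece by Theorem~\ref{glue}, hence flat by \eqref{excess}. (In a half-infinite tube use any distant ring.) Cut those of finite height along their middle rings and attach half-infinite cylinders. By Theorem~\ref{glue} the resulting surfaces carry their minimal metrics, and so does any surface glued as in the statement. By Lemma~\ref{rings} again, neither operation moves the remaining ends of these tubes or affects any other tube of height greater than one. So the two operations are inverse to each other.
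\end{proof}

\section{Feynman Decompositions}

\subsection{Widths}

We do not know that the end of a maximal tube moves continuously with the surface. We therefore locate rings by a different quantity.

\begin{df}
Let $c$ be a ring with a chosen side. Cut $Y$ along $c$ and let $c^+$ be the boundary circle of the chosen side. A path in the cut surface with both ends on $c^+$ is an {\bf essential arc} if it is not homotopic into $c^+$ relative to its ends. The {\bf width} of $c$ on that side is half the infimum of the lengths of essential arcs.
\end{df}

The width is finite unless the side is a punctured disk. Moving $c$ through a tube by a distance $t$ toward the chosen side lowers the width by exactly $t$. This is because projecting a flat collar to one of its boundary circles does not increase lengths.

\begin{lem}\label{collar}
Let $c$ be an isolated ring of finite width $w\ge5$ on one side. Then $c$ has a flat collar of height greater than $w-4$ on that side, made of isolated rings.
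\end{lem}

\begin{proof}
Let $\delta$ be the distance from $c^+$ in the cut surface. An arc with ends on $c^+$ that lies in $\{\delta<w\}$ is homotopic to a product of such arcs shorter than $2w$, so it is not essential. Thus $\{\delta<w\}$ lifts to $Y_c$, and $\delta$ takes every value in $[0,w)$. If the other copy $c^-$ of $c$ is in the same component, then $\delta\ge w-\frac12$ on it. Indeed, going to $c^-$, around it and back is an essential arc.

The points of $U=\{0<\delta<w-\frac32\}$ are isolated. To see this take a loop of length less than two at such a point. If it misses $c$, then joining it to $c^+$ gives an arc shorter than $2w$, which is not essential. If it meets $c$, it does so within length one in one of its two directions. The first such point lies on $c^+$, and we use that $c$ is isolated.

Lemma~\ref{harmonic} gives a holomorphic form $\omega$ on the connected set $U$, and it is nonzero near $c$. The set $K=\{\frac12\le\delta\le w-2\}$ is compact by Theorem~\ref{ends}, so it contains finitely many zeros. Choose $p$ with $w-\frac72<\delta(p)<w-3$ away from the horizontal segments of length one that end at these zeros. Then $p$ lies on an isolated ring homotopic to $c$, on which $\delta>w-4$. Apply Lemma~\ref{rings}.
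\end{proof}

\begin{lem}\label{local}
Let $(Y,\rho_Y)$ be assembled from pieces of negative Euler characteristic with collars of height greater than one. Let $c$ be a boundary circle of a piece $\Sigma$, facing inward, or a ring in $\Sigma$ not homotopic to the boundary. Then the width of $c$ can be computed using only arcs in $\Sigma$.
\end{lem}

\begin{proof}
An essential arc of length $L$ that leaves $\Sigma$ reaches a boundary circle $c'\ne c^+$ of $\Sigma$ within length $L/2$ of one of its ends. By Lemma~\ref{rings} the collar of $c'$ misses $c$. Follow the arc from that end to the ring at distance one from $c'$, go around this ring and return. We get an arc in $\Sigma$ of length at most $L-1$. It is essential because $c^+$ and $c'$ do not bound an annulus.
\end{proof}

Fix $\lambda\ge10$. By Lemma~\ref{collar} the tube at each puncture contains a unique ring of inward width $\lambda$, and extends a distance at least six beyond it. The {\bf standard coordinate} at the puncture is $e^{2\pi i\zeta}$, where $\zeta$ is the flat coordinate with $t=0$ on this ring. It is defined up to rotation.

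A {\bf neck} is an isolated ring whose widths $w_+$ and $w_-$ on the two sides are finite and at least $\lambda$. By Lemmas~\ref{rings} and \ref{collar}, the necks in one homotopy class form a closed flat cylinder of height $w_++w_--2\lambda\ge0$. We call it a {\bf propagator}. It has further collars of height six on both sides. The propagators and the ends are disjoint from each other, together with their collars.

\begin{df}
The {\bf vertex} $\V^\lambda_{g,n}\subset\M_{g,n}$ is the set of surfaces with no propagator of positive height. Its points are equipped with their standard coordinates.
\end{df}

\subsection{Topology}

\begin{prop}\label{compact}
The standard coordinates depend continuously on $Y\in\M_{g,n}$, on a neighborhood of the closed unit disk. The set $\V^\lambda_{g,n}$ is compact.
\end{prop}

\begin{proof}
Let $Y_k\to Y$ and $\rho=\rho_Y$. Let $c$ be a neck of $Y$ or the unit circle of a standard coordinate, and let $A$ be the tube of height ten centered on $c$. Choose a small disk $D$ away from $A$ and from the regions $t\ge-5$ of the ends. Holomorphic quadratic differentials are determined by their restrictions to $D$. So $Y_k$ can be represented by Beltrami coefficients supported in $D$ and tending to zero smoothly.

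Let $\rho_k$ be the conformal metric on $Y$ with the same area form as $\rho_{Y_k}$. Lengths in the two agree outside $D$, and in $D$ they agree up to a factor $\kappa_k\to1$. Multiplying $\rho_k$ by $\kappa_k$ on $D$ makes it admissible on $Y$. In the same way $\rho$ gives a competitor on $Y_k$. So the corrected $\rho_k$ form a minimizing sequence, and \eqref{parallel} gives $\|\rho_k-\rho\|_{L^2(Y)}\to0$. Isothermal coordinates converge smoothly, so the $\rho_k$ are bounded in $W^{1,2}_{loc}$ by Proposition~\ref{regular}.

Lemma~\ref{semistable} provides isolated rings $c_k\to c$ in $Y_k$, with flat forms $\omega_k\to d\zeta$ near $c$. The same holds for the unit circle at each puncture. There $\omega_k$ extends over the whole end by Lemma~\ref{rings} and Theorem~\ref{ends}, and it converges on the end by the maximum principle.

We claim that the finite widths of $c_k$ tend to those of $c$. Work in the cut surface enlarged by flat collars of height one, on which all these metrics are defined. The first part of Lemma~\ref{limits}, applied to a nearly shortest polygonal essential arc, bounds the upper limit.

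For the lower limit take nearly shortest essential arcs for $c_k$. Their lengths are bounded. After projecting them out of the ends, they lie in a fixed compact set. By \eqref{holder} we can cover this set with finitely many disks of intrinsic $\rho_k$-diameter less than $\frac14$ for all $k$. By admissibility, a path of length less than $\frac12$ in the universal cover meets at most one lift of each disk. So the arcs have lifts in a fixed compact subset of the universal cover. Along a subsequence their endpoints converge to points on two distinct lifts of $c^+$. The second part of Lemma~\ref{limits} proves the claim.

The claim gives the continuity of the standard coordinates. It also shows that having a neck with both widths greater than $\lambda$ is an open condition. Hence $\V^\lambda_{g,n}$ is closed.

Finally suppose that $Y$ has a very short hyperbolic geodesic, so that its cylinder $A_i$ has very large modulus. By \eqref{thin}, the number of disjoint subcylinders of height ten to which Lemma~\ref{semistable} does not apply is bounded in terms of $g$ and $n$. So $A_i$ contains two isolated rings that bound an annulus of modulus greater than $2\lambda$. This annulus is flat by Lemma~\ref{rings}, and its middle ring has both widths greater than $\lambda$. Thus $Y\notin\V^\lambda_{g,n}$, and Mumford's compactness criterion completes the proof.
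\end{proof}

\subsection{Diagrams and the Real Oriented Blowup}

\begin{df}
A {\bf diagram} of type $(g,n)$ is a point of $\MU_{g,n}$ whose normalized components all lie in vertices $\V^\lambda$, together with a height $h\in[0,\infty]$ for each node.
\end{df}

To {\bf glue} a node of finite height, rotate the standard coordinates $z,z'$ on its branches so that $\partial_z\otimes\partial_{z'}$ spans the tangent direction, and impose $zz'=e^{-2\pi h}$. This replaces the two unit disks by a flat cylinder of height $h$. Gluing all nodes of finite height defines a map $\Theta$ from diagrams to $\MU_{g,n}$.

\begin{lem}\label{compatible}
After gluing any set of nodes of finite height in a diagram, each component carries its minimal metric, and the remaining standard coordinates are unchanged. The propagators are the inserted cylinders and the propagators of the original components.
\end{lem}

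\begin{proof}
Removing the unit disks from a component leaves a piece with collars of height six. It is minimal by Theorem~\ref{glue}, and so is the glued metric by the same theorem. By Lemma~\ref{local} each boundary circle still has inward width $\lambda$. This identifies the standard coordinates and shows that the inserted cylinders are propagators. By Lemma~\ref{rings} any other neck lies in one piece, along with its collars. Its widths are the same before and after gluing, again by Lemma~\ref{local}.
\end{proof}

In particular, gluing a node of height zero turns a diagram into another diagram with the same image under $\Theta$. The diagrams with a given dual graph form a torus bundle over a product of vertices, times a cube, modulo isomorphisms. This space is compact by Proposition~\ref{compact}. Let $\MU^{diag}_{g,n}$ be the disjoint union of these finitely many spaces, with each diagram identified with the results of gluing its nodes of height zero.

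\begin{thm}\label{homeo}
For $\lambda\ge10$ the map $\Theta:\MU^{diag}_{g,n}\to\MU_{g,n}$ is a homeomorphism.
\end{thm}

\begin{proof}
Given a point of $\MU_{g,n}$, assign height $\infty$ to its nodes. In each normalized component, replace every propagator of positive height by a node, recording its height and its twist. By Theorem~\ref{glue} the new components carry their minimal metrics. By Lemmas~\ref{rings} and \ref{local}, the cuts are the unit circles of their standard coordinates, and no propagator of positive height remains. We obtain a diagram with positive heights that maps to the given point. By Lemma~\ref{compatible} it is the only one. Every diagram is identified with one that has positive heights, so $\Theta$ is bijective.

The map is given by plumbing along coordinates that vary continuously, by Proposition~\ref{compact}. So it is continuous as a map to the Deligne-Mumford space. In a fixed chart of that space, the equation of the divisor belonging to a node is the plumbing parameter times a nonvanishing factor. This factor is holomorphic in the plumbing parameters and, by Cauchy's formula, continuous in all the data. Hence the angles converge as well, and $\Theta$ is continuous as a map to $\MU_{g,n}$. Its source is compact and its target is Hausdorff.
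\end{proof}

Let $\Delta\V$ denote the surfaces obtained from one vertex by gluing two of its punctures with height zero and any twist. Let $\{\V,\V\}$ denote those obtained in the same way from two vertices. The {\bf geometric master equation}
\[ \partial\V+\Delta\V+\tfrac12\{\V,\V\}=0 \]
asks that these surfaces, with their remaining local coordinates, fill the boundary of the vertices once. The factor $\frac12$ accounts for the order of the two vertices, and the glued families are oriented as boundaries of the regions of positive height.

\begin{thm}\label{master}
Let $\lambda\ge11$. There is a homeomorphism $\MU_{g,n}\to\V^\lambda_{g,n}$, equivariant for permutations of the labels, which takes curves with $k$ nodes to surfaces with exactly $k$ necks. The boundary of $\V^\lambda_{g,n}$ in $\M_{g,n}$ is the set of surfaces in it that have a neck. It is the part of $\Delta\V\cup\{\V,\V\}$ of type $(g,n)$, with the same local coordinates, and a surface with one neck arises from exactly one gluing. Thus the geometric master equation holds.
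\end{thm}

\begin{proof}
Use diagrams for the parameter $\lambda-1$. A propagator of height $h$ for this parameter contains a propagator for $\lambda$ exactly when $h\ge2$, and the latter has height $h-2$. Every neck for $\lambda$ arises in this way. By Theorem~\ref{homeo}, $\V^\lambda_{g,n}$ is therefore homeomorphic to the space of diagrams with all heights in $[0,2]$. Applying one increasing homeomorphism $[0,\infty]\to[0,2]$ to all heights respects the identifications at height zero. It takes nodes of infinite height to necks for $\lambda$, which proves the first claim.

Now return to the parameter $\lambda$. The surfaces with a neck are the smooth surfaces in the image of the diagrams with at least one node, so they form a closed subset of $\M_{g,n}$. A surface with no neck is thus an interior point of $\V^\lambda_{g,n}$. A point of $\V^\lambda_{g,n}$ with a neck can be cut there into one or two points of vertices, as in the proof of Theorem~\ref{homeo}. Regluing with a small positive height shows that it is a boundary point. Conversely, by Lemma~\ref{compatible}, each gluing of height zero lies in $\V^\lambda_{g,n}$, keeps the other standard coordinates, and has its seam as a neck. The ways of obtaining a surface by one gluing therefore correspond to its necks. Surfaces with several necks form the corners.
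\end{proof}

\begin{rem}
The thresholds for $\lambda$ are not sharp. What matters is that they do not depend on $g$ or $n$, since the master equation relates all types. This uniformity comes from Lemma~\ref{collar}.
\end{rem}

It remains to decide whether $\rho_Y$ is continuous where several families of shortest curves cross. The numerical solutions in \cite{hz2} have curvature concentrated along lines, so one should not expect it to be smooth. A related question is whether the heights of maximal tubes in Corollary~\ref{cover} vary continuously with the surface. If they do, the widths could be dispensed with.

\begin{thebibliography}{KSV95}

\bibitem[Bav92]{bav} C. Bavard, \emph{In\'egalit\'es isosystoliques conformes}, Comment. Math. Helv. \textbf{67} (1992).

\bibitem[Bus92]{bus} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem[Cos09]{cos} K. Costello, \emph{The partition function of a topological field theory}, J. Topol. \textbf{2} (2009).

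\bibitem[CZ22]{cz} K. Costello and B. Zwiebach, \emph{Hyperbolic string vertices}, J. High Energy Phys. (2022), no.~2.

\bibitem[DLX]{dlx} C. Dong, Y. Li, and K. Xu, \emph{$W^{1,p}$-metrics and conformal metrics with $L^{n/2}$-bounded scalar curvature}, Commun. Contemp. Math.

\bibitem[EG92]{eg} L. C. Evans and R. F. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.

\bibitem[Fug57]{fug} B. Fuglede, \emph{Extremal length and functional completion}, Acta Math. \textbf{98} (1957).

\bibitem[Gro83]{gro} M. Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. \textbf{18} (1983).

\bibitem[HZ20a]{hz1} M. Headrick and B. Zwiebach, \emph{Convex programs for minimal-area problems}, Comm. Math. Phys. \textbf{377} (2020).

\bibitem[HZ20b]{hz2} M. Headrick and B. Zwiebach, \emph{Minimal-area metrics on the Swiss cross and punctured torus}, Comm. Math. Phys. \textbf{377} (2020).

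\bibitem[KSV95]{ksv} T. Kimura, J. Stasheff, and A. A. Voronov, \emph{On operad structures of moduli spaces and string theory}, Comm. Math. Phys. \textbf{171} (1995).

\bibitem[Loo95]{loo} E. Looijenga, \emph{Cellular decompositions of compactified moduli spaces of pointed curves}, The moduli space of curves, Progr. Math. 129, Birkh\"auser, 1995.

\bibitem[MP19]{mp} S. F. Moosavian and R. Pius, \emph{Hyperbolic geometry and closed bosonic string field theory, I}, J. High Energy Phys. (2019), no.~8.

\bibitem[Ran92]{ran} K. Ranganathan, \emph{A criterion for flatness in minimal area metrics that define string diagrams}, Comm. Math. Phys. \textbf{146} (1992).

\bibitem[Str84]{strebel} K. Strebel, \emph{Quadratic differentials}, Springer, 1984.

\bibitem[SZ96]{sz} A. Sen and B. Zwiebach, \emph{Background independent algebraic structures in closed string field theory}, Comm. Math. Phys. \textbf{177} (1996).

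\bibitem[WZ94]{wz} M. Wolf and B. Zwiebach, \emph{The plumbing of minimal area surfaces}, J. Geom. Phys. \textbf{15} (1994).

\bibitem[Z\'u\~n07]{zun} J. Z\'u\~niga, \emph{Compactifications of moduli spaces and cellular decompositions}, arXiv:0708.2441.

\bibitem[Zwi90]{z90} B. Zwiebach, \emph{Quantum closed strings from minimal area}, Modern Phys. Lett. A \textbf{5} (1990).

\bibitem[Zwi91]{z91} B. Zwiebach, \emph{How covariant closed string theory solves a minimal area problem}, Comm. Math. Phys. \textbf{136} (1991).

\bibitem[Zwi93]{z93} B. Zwiebach, \emph{Closed string field theory: quantum action and the Batalin-Vilkovisky master equation}, Nuclear Phys. B \textbf{390} (1993).

\end{thebibliography}

\end{document}
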